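\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Class numbers exactly divisible by three]
{Pairs of binary cubic forms and quadratic fields
whose class number is exactly divisible by three}
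\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a positive proportion of quadratic fields have $3$-class
group $\Z/3\Z$. More precisely, for a positive proportion of $d$ the
$3$-class groups of $\Q(\sqrt{-d})$ and $\Q(\sqrt{3d})$ are both cyclic
and nontrivial, and at least one has order $3$. The proof counts pairs of
binary cubic forms of discriminants $D$ and $-27D$, the two discriminants
in the Ohno--Nakagawa identity, according to a cubic residue symbol
between them.
\end{abstract}

\maketitle

\section{Introduction}

The class numbers of binary cubic forms, which are the coefficients of
Shintani's zeta functions \cite{Sh}, carry information on the class groups
$\Cl(D)$ of quadratic fields in two ways. Integral forms describe cubic
characters of class groups, and forms in the dual lattice describe ideal
classes of order $3$ (see \cite{Bh}). Ohno \cite{Oh} and Nakagawa
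\cite{Na} found an exact relation between the two class numbers at
discriminants $D$ and $-27D$. It refines Scholz's reflection theorem
\cite{Sc}, and Ohno and Taniguchi \cite{OT} completed its extension to all
invariant lattices. In this paper we count \emph{pairs} of forms, one from
each side of this relation, in order to determine the whole $3$-class
group of many quadratic fields.

Cohen and Lenstra \cite{CL} predict that every finite abelian $3$-group is
the $3$-class group of a positive proportion of quadratic fields. For
$\Z/3\Z$ the proportion should be about $28\%$ of the imaginary fields and
$14\%$ of the real ones. Put $h_3(D)=|\Cl(D)[3]|$. That the trivial group
occurs with positive proportion is classical.

\begin{thm}[Davenport and Heilbronn \cite{DH}]
The mean of $h_3(D)$ is $2$ over negative, and $4/3$ over positive,
fundamental discriminants.
\end{thm}

Nontrivial groups are harder, since a few fields of large rank might
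account for this mean. Improving on Soundararajan \cite{So}, Heath-Brown
obtained the following.

\begin{thm}[Heath-Brown \cite{HB}]
For each sign, $3$ divides $|\Cl(D)|$ for $\gg_\ep X^{9/10-\ep}$
fundamental discriminants with $0<\pm D\le X$.
\end{thm}

Bounds for the moments of $h_3(D)$ were given in \cite{HP}. According to
\cite[Remark 7.1]{TK}, Pagano has recently announced that the second
moment over imaginary fields is bounded, which gives $3\mid|\Cl(D)|$ for a
positive proportion of them. But no moment of $h_3(D)$ distinguishes
$\Z/3\Z$ from $\Z/9\Z$. To our knowledge, there is no odd prime $\ell$ for
which a nontrivial group has been shown to be the $\ell$-class group of a
positive proportion of quadratic fields. We prove such a result.

\begin{thm}[Main Theorem]\label{thm:main}
There is $c>0$ such that, for all large $X$, at least $cX$ squarefree
positive integers $d\le X$ with $d\equiv19\pmod{24}$ have the following
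property. The $3$-class groups of $\Q(\sqrt{-d})$ and $\Q(\sqrt{3d})$ are
both cyclic and nontrivial, and at least one of them is $\Z/3\Z$.
\end{thm}

\begin{thm}[Corollary to Theorem \ref{thm:main}]
When quadratic fields are ordered by absolute discriminant, those whose
class number is divisible by $3$ but not by $9$ have positive lower
density.
\end{thm}

The proof does not decide which of the two fields has the group $\Z/3\Z$,
so the corollary concerns real and imaginary fields taken together. Nor
does it give the conjectured density. One step of the proof is the bound
\begin{equation}\label{eq:second}
\sum_{|D|\le X}h_3(D)^2\ll X.
\end{equation}
We need a refinement of it, and prove both without using the announcement
above.

Our approach is the following. If $(\beta_1)=\fa_1^3$ in $\Q(\sqrt{-d})$
and $(\beta_2)=\fa_2^3$ in $\Q(\sqrt{3d})$, the cubic symbols
$(\beta_2/\fa_1)$ and $(\beta_1/\fa_2)$ test whether the classes of
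$\fa_1$ and $\fa_2$ are cubes. We cannot control either symbol, but we can
control their quotient. Pairs of forms with given leading coefficients
$x_1,x_2$ turn out to be parametrized by the zeros of one quadratic form in
six variables, modulo a torus attached to $\Q(\sqrt[3]{x_1/x_2})$. The
quotient of the symbols becomes an automorphic character of this torus.
When the first form lies high in the cusp, the zeros can be counted. We
find that such a form has on average at most $1+\delta$ partners for which
the quotient is trivial, whereas a form whose discriminant fails the
conclusion of the theorem has at least two.

The quotient was suggested by Iwasawa theory, where the two class numbers
are compared by means of a $3$-adic $L$-function (see \cite{KW}), and by
the pairings on class groups studied in \cite{LST}. Equation
\eqref{eq:syz} below is also the starting point of \cite{So,HB}. The use
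of torus orbits of cubic fields, and the need to bound their mass in the
cusp, are familiar from \cite{ELMV}.

Section \ref{sec:lift} gives the parametrization, and Section
\ref{sec:rec} computes the quotient of the symbols. In Section
\ref{sec:upper} we bound the mass in the cusp and deduce
\eqref{eq:second}. Theorem \ref{thm:main} is proved in Section
\ref{sec:main}.

\medskip
\noindent{\bf Notations.}
We put $\iota=\sqrt{-3}$ and $K=\Q(\iota)$; a bar denotes
$\iota\mapsto-\iota$. Places of $\Q$ are written $\nu$. Residue symbols and
Hilbert symbols are cubic, with $(a,b)_w=(b/w)^{\ord_wa}$ for a unit $b$
and $w\nmid3$. The letter $\eta$ is an arbitrarily small positive
exponent. It may change from line to line, and implied constants may depend
on it.

\section{Expressions by isotropic vectors}\label{sec:lift}

We write $(x,r,c,e)$ for the form $xU^3+3rU^2V+3cUV^2+eV^3$, and call it
integral if $x,r,c,e$ are. Its discriminant is $-27\Delta$, where
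\[
\Delta=x^2e^2-6xrce+4xc^3+4r^3e-3r^2c^2 .
\]
The quantities $z=r^2-xc$ and $y=2r^3-3xrc+x^2e$ satisfy
\begin{equation}\label{eq:syz}
y^2-\Delta x^2=4z^3 .
\end{equation}
If $x\ne0$, then $x,y,z$ determine the form up to the substitutions
$U\mapsto U+nV$, which change $r$ to $r+nx$.

For a quadratic field $E$ of discriminant $D_E$, let $\Sel(E)$ be the group
of $\beta_0\in E^\times$ with $(\beta_0)=\fa^3$, modulo cubes. Put
$[\alpha]=\Tr(\alpha/\sqrt{D_E})$. If $u,u'$ is a suitably oriented basis
of $\fa^{-1}$, then
\[
([\beta_0u^3],\,[\beta_0u^2u'],\,[\beta_0uu'^2],\,[\beta_0u'^3])
\]
is an integral form with $\Delta=D_E$ and
$\beta_0u^3=(y+x\sqrt\Delta)/2$. If the class of $\beta_0$ is nontrivial,
then $xy\ne0$. Let $|u|$ be the maximum of
$|D_E|^{-1/4}|\beta_0u^3|^{1/3}$ over the embeddings of $E$. For this norm
$\fa^{-1}$ has covolume $\asymp1$. Its first minimum
$\lambda=\lambda(\beta_0)\ll1$ depends only on the class, and a reduced
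basis gives a form with coefficients
\begin{equation}\label{eq:red}
\ll|D_E|^{1/4}(\lambda^3,\lambda,\lambda^{-1},\lambda^{-3}).
\end{equation}

\begin{defn}
A \emph{point} is a pair of solutions $(x_i,y_i,z_i,\Delta_i)$ of
\eqref{eq:syz} with $\Delta_1=-27D$, $\Delta_2=D$ and $P:=x_1x_2\ne0$. We
put $\beta_i=(y_i+x_i\sqrt{\Delta_i})/2$, with
$\sqrt{\Delta_1}=3\iota\sqrt{\Delta_2}$. A point is \emph{integral at $p$}
if it comes from two forms over $\Z_p$. A rational point is
\emph{fundamental} if $81D$ is the discriminant of a quadratic field other
than $K$, the $x_i$ are integers, it is integral at all $p\ne3$, and each
$\beta_i$ is a nontrivial element of $\Sel(E_i)$, where
$E_i=\Q(\sqrt{\Delta_i})$.
\end{defn}

Two nontrivial classes and two primitive vectors $u$ give a fundamental
point. Indeed, it suffices to replace each form by
$(3^jx,r,3^{-j}c,9^{-j}e)$ for some $j\le2$, which divides $\Delta$ by
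$9^j$ and preserves $\beta$.

Let $C$ be the cone of zeros of
\[
Q(v)=2r_1w_2+6r_2w_1+m_1^2+3m_2^2,\qquad v=(r_1,r_2,m_1,m_2,w_1,w_2),
\]
and let $G=\mathrm{SO}(Q)$. Given $x=(x_1,x_2)$ over a field $F$ of
characteristic zero, consider the \'etale algebras $L=F[\theta]$, where
$\theta^3=x_1/x_2$, and $L[\iota]$. Put $\vt=\iota\theta$. The conjugates
of $\kappa\in L[\iota]$ over $F[\iota]$ are written
$\kappa,\kappa',\kappa''$, and $N\kappa$ is their product. We identify $v$
with
\[
\kappa=A_0+A_1\theta+A_2x_2\theta^2,
\]
where $A_0=r_1+Pw_1\iota$, $A_1=Pw_2+r_2\iota$ and $A_2=m_1+m_2\iota$.
Multiplying out, we can define $y_i,z_i$ by
\begin{equation}\label{eq:kappa}
\kappa\bar\kappa=z_1+PQ(v)\theta-\vt^2z_2,\qquad
N\kappa=k:=(y_1+\vt^3y_2)/2 .
\end{equation}
If $v\in C$, comparing norms shows that these form a point. We call $v$ a
\emph{lift} of it. The equations are symmetric under exchanging the indices
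and replacing $(\vt,\kappa)$ by $(1/\vt,\kappa/\vt)$. This replaces $x$ by
$(x_2,-27x_1)$, and permutes the coordinates of $v$ up to signs and powers
of $3$.

The two-dimensional torus
\[
T=T_x=\{t\in L[\iota]^\times\mid t\bar t=1,\ Nt=1\}
\]
lies in $G$. It acts simply transitively on the lifts of a point with
$(z_1,z_2)\ne0$, since two conjugates of $\kappa\bar\kappa$ are then
nonzero. Its Lie algebra has the basis $\xi_1=\iota x_2\theta^2$,
$\xi_2=\iota x_2\theta$, and
\begin{equation}\label{eq:xi}
\begin{split}
\xi_1v&=(-3x_1r_2,\ Pm_1,\ -3Pw_1,\ r_1,\ x_1w_2,\ -3m_2),\\
\xi_2v&=(-3Pm_2,\ x_2r_1,\ -3r_2,\ Pw_2,\ m_1,\ -3x_2w_1).
\end{split}
\end{equation}
Let $\omega$ be the invariant form dual to $\xi_1\wedge\xi_2$. Up to an
absolute constant it is $P^{-1}dt\,dt'/tt'$.

Now let $x\in\Z^2$ and $p\ge7$. If $p\nmid P$, then $\Z_p^6$ is the maximal
order of $L_p[\iota]$, and we let $T_p$ be the maximal compact subgroup of
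$T(\Q_p)$. If $p\mid P$, we let $T_p=\exp(\Z_p\xi_1+\Z_p\xi_2)$, which has
volume $1$ for $|\omega|$. It preserves $\Z_p^6$, because the matrices in
the exponent are integral and their sixth powers vanish modulo $p$. We
normalize $dt$ by $\vol T_p=1$ for $p\ge7$, and take $dt=|\omega|$ for
$\nu\mid30\infty$.

Suppose that $p\ge7$ and $\ord_px_1=\ord_px_2=1$. Here we need some further
lattices. The form $PQ$ is unimodular on $\Lambda'=\Z_p[\iota,\theta]$. The
equations $\kappa\bar\kappa=\kappa'\kappa''=0$ define six planes over
$\overline{\mathbb F}_p$, so they hold on $O(p)$ lines $l$ of
$\Lambda'/p\Lambda'$. Lift a generator of $l$ to an isotropic $\kappa_l$,
and put
\[
\Lambda_l=\Z_p\kappa_l+p\{w\in\Lambda'\mid w\perp l \bmod p\}.
\]
This is $p$ times a Kneser neighbour of $\Lambda'$. It is therefore
unimodular for $Q$, and is a $G(\Q_p)$-translate of $\Z_p^6$. It contains
every isotropic vector which reduces to a generator of $l$. Its isotropic
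vectors have $p\mid z_i$ and $p^2\mid y_i$, so their points come from the
integral forms $(x_i,0,-z_i/x_i,y_i/x_i^2)$. For such $p$ put
\[
\Phi_p=1_{\Z_p^6}+2p^{-2}\sum_l1_{\Lambda_l}.
\]
At every other place let $\Phi_\nu$ be the characteristic function of the
unit box. Define
\[
I_\nu(v)=\int_{T(\Q_\nu)}\Phi_\nu(tv)\,dt .
\]
The two propositions of this section bound these integrals from below and
from above.

\begin{prop}\label{prop:lift}
Consider points with $Dz_1z_2k\bar k\ne0$.
\begin{enumerate}
\item A fundamental point has a rational lift. A point over $\Q_\nu$ for
which $\beta_2$ is a cube has a lift over $\Q_\nu$.
\item If $v$ lifts a fundamental point and $p\ge7$, then $I_p(v)\ge1$. If
also $p\nmid\gcd(x_1,z_1)$, the point has a lift in $\Z_p^6$.
\item Let a pair of forms vary in a compact set over $\Q_\nu$ on which
$D\ne0$. If its point has a lift, it has one in a fixed bounded set.
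\end{enumerate}
\end{prop}

\begin{prop}\label{prop:fibre}
Let $x$ be integral, or bounded if $\nu=\infty$. Let $v\in C(\Q_\nu)$
satisfy $\kappa\bar\kappa\ne0$ and $I_\nu(v)\ne0$. Put
$W=|P|\max_i(|y_i|,|z_i|)$ and $\cL=(1+|\log W|)^2$, the logarithm being to
base $p$ if $\nu=p$.
\begin{enumerate}
\item $I_\nu(v)\ll\cL\prod_i\max(|x_i|,|z_i|)^{-1}$.
\item If $D\ne0$, then $I_\infty(v)\ll|D|^{-1/2-\eta}$ and
$I_p(v)\ll(1+j)^2p^j$, where $j=\max(0,\lfloor\frac12\ord_pD\rfloor)$.
\item If $p\ge7$ and $p^2\nmid P$, then $I_p(v)\ll\cL$. Moreover
$I_p(v)\le1$ unless $p^2\mid D$ and $p\mid z_1,z_2$.
\end{enumerate}
\end{prop}

We first record the algebra that is needed.

\begin{lem}\label{lem:alg}
The point of $v\in C$ comes from forms $(x_i,r_i,c_i,e_i)$, where
$c_i,e_i\in\Z[1/3][x,v]$ are homogeneous in $v$ of degrees $2$ and $3$.
Let $J$ be the ideal of $\Z[1/3][x,v]$ given by
\[
J=(P,\ r_1r_2,\ x_2r_1^2,\ x_1r_2^2,\ r_1m_1,\ r_2m_2).
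\]
Then $D\in J^2$ and $(x_1,z_1)(x_2,z_2)\subset J$. Also $J$ is contained in
the ideal generated by $P$ and the $2\times2$ minors of $(\xi_1v,\xi_2v)$.
\end{lem}

\begin{proof}
We have
\begin{gather*}
z_1=A_0\bar A_0+x_1\Tr A_1\bar A_2,\qquad
3z_2=A_1\bar A_1+x_2\Tr A_0\bar A_2,\\
k=A_0^3+\theta^3A_1^3+x_1PA_2^3-3x_1A_0A_1A_2 .
\end{gather*}
Solving for $c_1$ and $e_1$ gives
\begin{align*}
c_1&=-6r_2m_2-2Pm_1w_2-3Px_2w_1^2,\\
e_1&=-18r_2^2w_2+2x_2m_1(m_1^2-9m_2^2-6r_1w_2+9r_2w_1)\\
&\qquad-27x_2^2r_1w_1^2+2x_2Pw_2(x_1w_2^2+9m_2w_1).
\end{align*}
Likewise $z_2\equiv r_2^2+\frac23x_2r_1m_1$ and
$y_2\equiv2r_2^3+2x_2r_1r_2m_1$ modulo $x_2^2$, so $c_2,e_2$ are
polynomials. The formulas show that $c_1,x_1e_1\in J$ and
$r_1^3e_1\in J^2$, whence $\Delta_1\in J^2$. Finally
$(x_i,z_i)=(x_i,r_i^2)$, and the last five generators of $J$ are, up to
units, minors of \eqref{eq:xi} modulo $P$.
\end{proof}

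\begin{proof}[Proof of Proposition \ref{prop:lift}]
(1) We have $k=\beta_1+\vt^3\beta_2$. Let $w$ be a place of $K$, and let
$(\ ,\ )'$ be the product of the Hilbert symbols of the factors of
$K_w[\sqrt D]$. The norms of the $\beta_i$ are cubes, so the Steinberg
relation gives
\[
1=(\beta_1/k,\ \vt^3\beta_2/k)'=(\beta_1,\beta_2)'\,(k,x_1/x_2)_w^{-2}.
\]
If $\beta_2$ is a local cube, $k$ is thus a local norm from $L[\iota]$. For
a fundamental point $(\beta_1,\beta_2)'=1$ at all $w\nmid3$, so $k$ is a
global norm by reciprocity and Hasse's norm theorem. In either case write
$k=N\alpha$. Then $\gamma=(z_1-\vt^2z_2)/\alpha\bar\alpha$ lies in $L$ and
has norm $1$, and $\kappa=\alpha/\gamma'$ is a lift.

(2) A lift in $\Z_p^6$ gives $I_p\ge1$. Since $p^2\nmid D$, we have two
facts. If $p\mid x_i,z_i$, then $p\mid D$, $\ord_px_i=\ord_pz_i=1$ and
$p^2\mid y_i$. If $p\mid z_i$ and $p\nmid x_i$, then $p\nmid D$. Hence, up
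to the symmetry, one of the following four cases holds.

\emph{Case (a): $p\nmid P$.} Let $n_j$ and $\bar n_j$ be the valuations of
the conjugates of $\kappa$ and $\bar\kappa$. Then $n_j+\bar n_j$,
$\sum n_j$ and $\sum\bar n_j$ are nonnegative. If $L_p[\iota]$ splits
completely, $T(\Q_p)$ adds $(m,-m)$ to $(n,\bar n)$ for any $m\in\Z^3$ of
sum $0$. If $L_p=\Q_p\times K_p$ with $K_p$ a field, then
$\bar n=(n_0,n_2,n_1)$, and $m=(0,1,-1)$ is available. If $L_p$ is a field,
the $n_j$ are equal, as are the $\bar n_j$. In each case a translate of
$\kappa$ is integral.

\emph{Case (b): $p\mid P$, $p\nmid z_1$, $p\mid Dx_1$, and $z_2/x_2$,
$y_2/x_2^2$ are integral.} By \eqref{eq:syz} there is $s_1\in\Z_p^\times$
with $s_1^2=z_1$ and $y_1\equiv2s_1^3\bmod p$. Also
$k/\bar k\equiv1\bmod P$. Using binomial series, put
\[
\kappa=s_1\,(k/\bar k)^{1/6}\,(1-\vt^2z_2/z_1)^{1/2}.
\]
This satisfies \eqref{eq:kappa}. The last factor lies in the ring
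$\Z_p+\Z_pP\theta+\Z_px_2\theta^2$, so $v\in\Z_p^6$.

\emph{Case (c): $p\mid x_1,x_2$ and $p\nmid z_1z_2$.} Choose $s_i$ with
$s_i^2=z_i$ and $y_i\equiv2s_i^3\bmod x_i^2$, and put
$k_0=s_1^3+\vt^3s_2^3$. Then $k_0\bar k_0=k\bar k$ and
$|k-k_0|\le|P|\max(1,|\theta^3|)$. For one embedding of $K$ we have
$|k_0|=\max(1,|\theta^3|)$. Hence $k/k_0\equiv1\bmod P$ for that embedding,
and so for both. Thus
\[
\kappa=(k/k_0)^{1/3}(s_1+\vt s_2)
\]
is a lift in $\Z_p^6$.

\emph{Case (d): $p\mid x_1,x_2,z_1,z_2$.} Here $p^2\mid k$, and the
conjugates of $\kappa\bar\kappa$ have valuations $\ord k\bar k-2,1,1$. As
in (a), we can arrange that $n=(\ord k-1,1,0)$ and
$\bar n=(\ord\bar k-1,0,1)$. Then $t\kappa$ lies in some $\Lambda_l$ for
every $t$ in the maximal compact subgroup. This subgroup has volume at
least $(p-1)^2\ge p^2/2$, so $I_p\ge1$.

(3) If $x_i$ is small, then $r_i$ and $z_i$ are bounded away from $0$,
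because $D$ is. If both $x_i$ are small, use the formula of (c). If one is
not small and the other is sufficiently small, use that of (b). Otherwise
$x$ lies in a compact subset of $(\Q_\nu^\times)^2$, and the argument of
(a) applies to logarithms of absolute values, with bounded error.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibre}]
We use two bounds. First, if $\Phi_\nu(tv)\ne0$, the conjugates of
$t\kappa$ and $\bar t\bar\kappa$ are $\ll|P|^{-O(1)}$. Either one of
$k,\bar k$, or two conjugates of $\kappa\bar\kappa$, are $\gg W^{O(1)}$. So
the absolute values of the conjugates of $t$ are determined up to factors
$O(W^{-O(1)})$. In view of the formula for $\omega$, these $t$ have volume
\begin{equation}\label{eq:crude}
\ll\cL|P|^{-1}.
\end{equation}
Secondly, a minor of $(\xi_1tv,\xi_2tv)$ is the Jacobian of the map from
$t$ to two coordinates of $tv$. By B\'ezout's theorem, that map has
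boundedly many preimages where the Jacobian is nonzero. So the $t$ for
which $tv$ is in the unit box and some minor has size at least $b$ have
volume $\ll b^{-1}$.

By Lemma \ref{lem:alg}, at each $tv$ in the box either $P$ or some minor
has size $\gg\prod\max(|x_i|,|z_i|)$, and either $P$ or some minor has size
$\gg|D|^{1/2}$. As $W\gg|DP^3|$, this proves (1) and (2) for the unit box.
Now consider the $\Lambda_l$. A vector outside $p\Lambda'$ lies in at most
one of them, and an isotropic vector in $p\Lambda'$ has $p^4\mid D$. By
\eqref{eq:crude} they contribute $O(\cL)$, or $O(p\cL)$ if $p^4\mid D$.
This is acceptable in both (1) and (2).

For (3), let first $p\nmid P$. Then \eqref{eq:crude} gives $I_p\ll\cL$. If
some $y_i$ or $z_i$ is a unit, its proof shows that $t$ is unique modulo
$T_p$. If $\ord_pP=1$, the logarithm shows that $T(\Q_p)$ is the product of
$T_p$ and the cube roots of unity of $K$. So $I_p\le3$. If $I_p>1$, some
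lift has both $\kappa$ and $\iota\kappa$ in $\Z_p^6$. This forces
$p\mid r_1,r_2$, and hence $p\mid z_1,z_2$ and $p^2\mid D$ by Lemma
\ref{lem:alg} and its proof.
\end{proof}

\section{A reciprocity law}\label{sec:rec}

In this section $E_1$ is imaginary and $3$ is inert in it, so that $3$
ramifies in $E_2$. Let $\Sel_0(E_i)\subset\Sel(E_i)$ consist of the classes
which are cubes at $3$. For $\beta_i\in\Sel_0(E_i)$, adjoining
$\sqrt[3]{\beta_i}$ to $E_1E_2$ gives an unramified extension. Let $\chi_i$
be the corresponding residue symbol, a character of $\Cl(E_1E_2)$.

\begin{defn}
If $(\beta_i)=\fa_i^3$, we put
$\langle\beta_1,\beta_2\rangle=\chi_2(\fa_1)\chi_1(\fa_2)^{-1}$. We write
$\langle\beta_1,\beta_2\rangle_p$ for the contribution of the primes above
$p$.
\end{defn}

This is a bimultiplicative pairing of the two groups.

\begin{prop}\label{prop:crit}
Let $1\ne\beta_1\in\Sel_0(E_1)$. Suppose that
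$\langle\beta_1,\beta_2\rangle\ne1$ for all nontrivial
$\beta_2\in\Sel_0(E_2)$. Then the $3$-class groups of $E_1$ and $E_2$ are
cyclic and nontrivial, and one of them has order $3$.
\end{prop}

\begin{proof}
The prime of $E_j$ above $3$ has order at most $2$ in the class group, so
it splits in every unramified cyclic cubic extension. As in \cite{Sc},
Kummer theory therefore gives $|\Sel_0(E_i)|=|\Cl(E_j)[3]|$ for $i\ne j$.
Also $\Sel(E_1)\cong\Cl(E_1)[3]$. The hypothesis now yields
\[
3\ge|\Sel_0(E_2)|=|\Cl(E_1)[3]|\ge|\Sel_0(E_1)|=|\Cl(E_2)[3]|\ge3 .
\]
For $\beta_2\ne1$, one of $\chi_2(\fa_1)$ and $\chi_1(\fa_2)$ is
nontrivial. So one of the two cyclic groups has an element of order $3$
which is not a cube.
\end{proof}

For $a,b\in L_p[\iota]^\times$, let $\{a,b\}_p$ be the product of their
Hilbert symbols over the factors of $L_p[\iota]$. Conjugation inverts it.
Hence $\{a,b\}_p=1$ whenever $\bar a=\pm a$ and $\bar b=\pm b$.

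\begin{prop}\label{prop:rec}
Consider a fundamental point with $\beta_i\in\Sel_0(E_i)$, and put
$\rho=z_1/(\vt^2z_2)$. Let $p\ge7$ and $p\nmid\gcd(x_1,z_1)$. Then there is
a lift $\kappa\in\Z_p^6$ such that
\[
\langle\beta_1,\beta_2\rangle_p=\{\rho,t\kappa\}_p\qquad(t\in T_p).
\]
\end{prop}

\begin{proof}
As $Nt=1$, we have $\{\rho,t\}_p=\{\theta,t\}_p$, which is $1$ on $T_p$. So
we take $t=1$. The symmetry between the indices inverts both sides. We use
the lifts of cases (a)--(c) above.

In case (b), $\beta_1$ is a unit and a cube at $p$, and $\kappa$ is $s_1$
times a principal unit. Both sides are $1$.

In case (c) both $\beta_i$ are units, so the left side is $1$. Put
$s=s_1/\vt s_2$. Then $\rho=s^2$, and $\kappa$ is $\vt s_2(1+s)$ times a
principal unit. Both $\{s,\vt s_2\}_p$ and $\{s,1+s\}_p$ are $1$.

In case (a), put $a=\ord_pz_1$ and $b=\ord_pz_2$; we may assume $a\ge b$.
If $a=0$, then $\rho\equiv1$ at every prime dividing $\kappa$, and both
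sides are $1$. If $a>0$, then $p\nmid Dy_1$, and the $p$-part of $\fa_1$ is
$\mathfrak p^a$ for a split prime $\mathfrak p$. Modulo $\mathfrak p$ we
have $\beta_2\equiv k/\vt^3$. If $b=0$, then $\kappa$ is a unit. Both sides
equal $\prod_{\pi\mid p}(k/\pi)^a$, the product being over primes of $K$,
because $\prod_{\pi\mid p}(\vt^3/\pi)=1$.

Finally let $b>0$. Then $p$ splits in $E_1$, $E_2$ and $K$. Since
$k+\bar k=y_1$, there is $\pi\mid p$ at which $k$, and hence $\kappa$, is a
unit. At one prime of $E_1E_2$ above $\pi$ we have $\ord\beta_1=3a$ and
$\beta_2\equiv k/\vt^3$. At the other, $\ord\beta_2=3b$ and
$\beta_1\equiv k$. The automorphisms fixing $E_1$ and $E_2$ show that
$\bar\pi$ makes the same contribution. So the left side is
$(k/\pi)^{2(a-b)}(\vt^3/\pi)^{-2a}$. Splitting the right side between $\pi$
and $\bar\pi$, we get
\[
\{\rho,\kappa\}_p=\{\rho,\kappa\}_\pi\{\rho,\bar\kappa\}_\pi^{-1}
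=\{\rho,\kappa\}_\pi^2\{\rho,\kappa\bar\kappa\}_\pi^{-1}.
\]
Here $\{\rho,\kappa\}_\pi=(k/\pi)^{a-b}$. Since
$\kappa\bar\kappa=-\vt^2z_2(1-\rho)$, we also have
$\{\rho,\kappa\bar\kappa\}_\pi=\{z_1,\vt^2z_2\}_\pi=(\vt^6/\pi)^a$. The two
sides agree.
\end{proof}

\section{Upper bounds for pairs of forms}\label{sec:upper}

Let $X\ge1$ and $0<\lambda_1,\lambda_2\ll1$. Put
\[
Y=(\lambda_1\lambda_2)^{-1},\qquad B_i=\lambda_i^3X^{1/4},\qquad Z=B_1B_2 ,
\]
and assume $Y\ge1$ and $B_i\gg1$. Then $Z^2Y^6=X$ and
$(\lambda_1/\lambda_2)^{\pm1}\ll Y$. By the \emph{dilation} we mean the map
which multiplies the coefficients of the $i$-th real form by
$X^{1/4}(\lambda_i^3,\lambda_i,\lambda_i^{-1},\lambda_i^{-3})$. On lifts it
multiplies $x_i,r_i,m_i,w_i$ by $B_i$, $X^{1/4}\lambda_i$, $Y$,
$X^{1/4}\lambda_i/Z$. Thus it acts on $v$ as $Yh$ with $h\in G(\R)$. It
multiplies $D$ by $X$ and divides volumes in $T(\R)$ by $Z$.

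To $g\in G(\A)$ we attach the lattice
$\Lambda_g=\{v\in\Q^6\mid g_pv\in\Z_p^6\text{ for all }p\}$, with the norm
$\|v\|=|g_\infty v|_{\sup}$. Choose rational coordinates in which
$Q=n_1n_1'+n_2n_2'+m_1^2+3m_2^2$. By reduction theory \cite[Chapter 5]{PR},
$g=g_0a\gamma$, where $g_0$ is in a fixed compact set, $\gamma\in G(\Q)$,
and $a\in G(\R)$ multiplies $n_i,n_i'$ by $a_i,a_i^{-1}$ with
$a_1\ll a_2\ll1$. So $\Lambda_g$ contains vectors $v_1,v_2$, with
$\|v_i\|\asymp a_i$, which span an isotropic plane $\Pi$.

Let $\Omega$ be the disjoint union of copies of $T_x(\A)/T_x(\Q)$, one for
each $x\in\Z^2$ with $0<|x_i|\ll B_i$ and each term in the expansion of
$\prod_p\Phi_p$. Give a copy the measure $Z\,dt$ times the coefficient of
that term, and call the total measure $\mu$. A term is the characteristic
function of $g_1\widehat\Z^6$ for some $g_1\in G(\A_f)$, and to $t$ we
attach $g=h^{-1}g_1^{-1}t$. The isotropic vectors of $\Lambda_g$ give
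points coming from forms which are integral, up to a bounded power of $3$.

If $x_1/x_2$ is a cube, then $L[\iota]=K^3$ and $T(\A)=\A_K^\times$, acting
by $(\bar t/t,t,1/\bar t)$. In this case we keep in $\Omega$ only the
ideles with $|\log|t||\ll\log(2+YZ)$. By the product formula, this loses no
vector with $N\kappa\ne0$ and $\|v\|\ll Y$.

On $\Omega$ let $\cE$ be the sum of the two quantities
\[
\frac{Y^3\log2Y}{a_1}\quad\text{and}\quad\frac{Y^2}{a_1a_2}.
\]
The first is included only if $a_2\gg1/Y$, and the second only if $D$ does
not vanish identically on $\Pi$. With $D_0$ running over $1$ and the
fundamental discriminants, put
\[
\sigma(X)=\sup_{1\le X'\le X}\frac1{X'}\sum_{|D_0|\le X'}h_3(D_0)^2 .
\]
We write $\sigma=\sigma(C_0X)$ for a large constant $C_0$, and
$\cM=Z^2+Z^{7/4}Y^\eta$. Our aim is the following pair of results.

\begin{prop}\label{prop:cusp}
\leavevmode
\begin{enumerate}
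\item $\mu(\Omega)\ll\cM$.
\item The set on which $a_1\le\ep$ and $x_1/x_2$ is not a cube has measure
$\ll\cM(\sigma Y\ep^3+\ep^{6/5})$.
\item $\int_\Omega\cE\,d\mu\ll
\sigma^{19/20}\bigl(Z^2Y^{3.96}+Z^{7/4}Y^4(YZ)^\eta\bigr)$.
\end{enumerate}
\end{prop}

\begin{thm}\label{thm:pairs}
The function $\sigma(X)$ is bounded. The number of pairs of nontrivial
classes $\beta_i\in\Sel(E_i)$ with $|D_{E_2}|\asymp X$ and
$\lambda(\beta_i)\le\lambda_i$ is $\ll X\lambda_1^2\lambda_2^2+X^{19/20}$.
\end{thm}

Three lemmas are required.

\begin{lem}\label{lem:count}
\leavevmode
\begin{enumerate}
\item On $\Omega$, the number of isotropic $v\in\Lambda_g$ with $D\ne0$ and
$\|v\|\ll Y$ is $\ll Y^4+\cE$.
\item Let $\Phi$ be a continuous function of compact support on $\A^6$,
locally constant in the finite variables. Let $Y$ act at the real place.
As $Y\to\infty$,
\[
\sum_{v\in C(\Q)}\Phi(Y^{-1}gv)
=Y^4\Bigl(\int_{C(\A)}\Phi\,\Bigl|\frac{dv}{dQ}\Bigr|+o(1)\Bigr),
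\]
uniformly for $g\in G(\A)$ with $a_1\ge Y^{-1/2}$ and for $\Phi$ in a
compact family.
\end{enumerate}
\end{lem}

\begin{proof}
After applying $\gamma$ and clearing a bounded denominator, we are counting
integer zeros with $n_i\ll Y/a_i$, $n_i'\ll Ya_i$ and $m_i\ll Y$.

(1) If $n_1'=n_2'=0$, then $v\in\Pi$, which gives the second term of $\cE$.
Otherwise $a_2\gg1/Y$, and $j=\gcd(n_1',n_2')\ll Y$ divides
$m_1^2+3m_2^2$. There are $O(Y^2b(j))$ such $m$, where the density $b(j)$
satisfies $\sum_{j\le U}b(j)\ll\log2U$. If $n_1'=0$, then $n_1$ is free and
$n_2$ is determined. This gives the first term of $\cE$. If $n_1'\ne0$, put
$s=\max(a_1|n_2'|,a_2|n_1'|)/j\ll Ya_1a_2/j$. There are $O(Y/s)$ solutions
$(n_1,n_2)$, and $O(s^2/a_1a_2)$ pairs $(n_1',n_2')$ in a dyadic range of
$s$. The total is $\ll Y^4\sum b(j)/j\ll Y^4$.

(2) By compactness we may absorb $g_0$ into $\Phi$. By approximation we may
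take a product of smooth weights in the six variables, with fixed
congruence conditions. The divisor bound shows that the zeros with
$n_1n_1'n_2n_2'=0$ number $O(Y^{7/2+\eta})$. The others are counted by
$\int_0^1S_1S_2S_3\,d\alpha$, where $S_1,S_2$ are the exponential sums over
nonzero $n_i,n_i'$ and $S_3$ is the sum over $m$. The divisor bound gives
$\int_0^1|S_i|^2\,d\alpha\ll Y^{2+\eta}$ for $i=1,2$, whatever $a_i$ is.
Take as major arcs $|\alpha-b/q|\le Y^{\delta-2}$ with $q\le Y^\delta$,
where $\delta$ is small. Off them Weyl's inequality saves a power of $Y$ in
$S_3$, so the minor arcs give $o(Y^4)$. Every variable has a range
$\gg Y^{1/2}$, so on the major arcs each sum is a complete sum times an
integral, with a power saving. The singular series and integral converge
absolutely, and their product is the stated main term.
\end{proof}

Let $H=H(x)$ be the part of $|P|$ supported on the primes with $p\mid30$ or
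$p^2\mid P$. Write $H=H_1H_2$ with $H_i\mid x_i$. Up to a bounded factor
$H$ is squarefull, and each value is taken by $O(ZH^{-1+\eta})$ of our $x$.

\begin{lem}\label{lem:mass}
Let $S$ consist of $\infty$ and the primes below some $p_0\ge7$. If
$x_1/x_2$ is not a cube, let $L_S(x)$ be the value at $s=1$ of
$\sum(x_1x_2^2/\fn)N\fn^{-s}$, summed over ideals of $K$ prime to $S$.
\begin{enumerate}
\item If $dt=|\omega|$ at all places of $S$, then
$\vol(T(\A)/T(\Q))\le3L_S(x)$.
\item $\sum_xL_S(x)^2\ll_SZ$. As $B_1\asymp B_2\to\infty$, the mean of
$L_S(x)$ over a dilated box, with fixed congruence conditions at $S$, tends
to $1+O(1/p_0)$.
\item $\mu(H\ge M)\ll\cM M^{-1/5}$ for $M\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The character group $\widehat T$ affords the two-dimensional
representation of the Galois group $S_3$. So the volume is $L_S(x)$ times
the Tamagawa number, which is at most $|H^1(S_3,\widehat T)|$ by Ono's
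formula \cite{On}. An involution permutes a basis of $\widehat T$, so this
group has odd order. It therefore embeds in
$H^1(\Z/3\Z,\Z[\zeta_3])=\Z/3\Z$.

(2) We use the zero density theorem for Hecke characters \cite{Hu} in the
following form. For some $\delta>0$, all but $O(Z^{1/10})$ primitive ray
class characters of $K$ with conductor of norm $O(Z^2)$ have no zero with
$\Re s\ge1-\delta$ and $|\Im s|\le Z$. Each character arises from
$O(Z^{1/2+\eta})$ values of $x$, and $L_S(x)\ll Z^\eta$. So the exceptions
are negligible. For the other $x$, shifting a contour truncates the series
at $N\fn\le Z^{1/10}$ with a power saving. Now expand, and sum over the
longer variable. The resulting character is nonprincipal unless $N\fn$, or
in the second moment $N\fn_1\fn_2$, is squarefull. Both assertions follow.

(3) The coefficients in $\prod_p\Phi_p$ add up to $O(H^\eta)$. For
non-cubes, apply (1), (2) and Cauchy's inequality, noting that
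$\sum_{x:H\ge M}H^\eta\ll ZM^{-1/2+\eta}$. There are
$\ll\sum_{a,b}\min(B_1/a^3,B_2/b^3)\ll Z^{1/2}$ values of $x$ for which
$x_1/x_2$ is a cube. For each of them, the product formula shows that $dt$
is $O(Z^\eta)$ times the standard measure on $\A_K^\times$. Their total
mass is thus $\ll Z^{3/2}(YZ)^\eta$. This suffices, as $H\ll Z$.
\end{proof}

\begin{lem}\label{lem:short}
Let $\ep\ll1$. Integrate, over the part $H\le M$ of $\Omega$, the number of
isotropic $v\in\Lambda_g$ with $\|v\|\le\ep$ and $\kappa\bar\kappa\ne0$.
\begin{enumerate}
\item The vectors with $D\ne0$ contribute $\ll Z^2\sigma YM^\eta\ep^4$.
\item The vectors with $D=0$ contribute $\ll Z^2(M^\eta\ep^2+\ep^{6/5})$.
\end{enumerate}
\end{lem}

\begin{proof}
Unfolding bounds the integral by the sum of $\prod_\nu I_\nu$ over rational
points, where $I_\infty$ is taken at $(x_i/B_i)$ and $h^{-1}v/\ep$. Put
$X_\ep=\ep^6Z^2$ and $R_i=\ep(B_iZ)^{1/3}$. The points which occur have
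\[
x_i\ll B_i,\qquad z_i\ll R_i^2,\qquad y_i\ll R_i^3,\qquad D\ll X_\ep .
\]
We ignore bounded powers of $3$ in denominators.

(1) Write $D=D_0n^2$, and let $n_3^3$ be the largest cube dividing $n$. For
each $i$ there are $\ll h_3(D_0)n_3n^\eta$ classes of forms. Indeed, by
class field theory there are $\ll h_3(D_0)m^\eta$ \'etale cubic algebras
$F$ of discriminant $D_0m^2$. Their orders, counted by index, have the
generating series $\zeta(2s)\zeta(3s-1)\zeta_F(s)/\zeta_F(2s)$ by
\cite{DW}. Replacing $D_0$ by its reflection changes $h_3$ by a factor at
most $3$ by \cite{Sc}.

A point is determined, up to signs, by two classes and a primitive vector
$u$ for each. We may regard $u$ as lying in a lattice of covolume
$\asymp|D|^{1/2}$ in $\R[\sqrt{\Delta_i}]$. Its conjugates are $O(R_i)$,
and the difference of their cubes is $O(B_i|D|^{1/2})$. This region is
covered by a disc and $O(\log(2+X_\ep/|D|))$ centred rectangles, of total
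area $O(B_i^{2/3}|D|^{1/3})$. A symmetric convex set contains
$O(1+\text{area}/\text{covolume})$ primitive vectors. Since
$B_i^{2/3}X_\ep^{-1/6}=\lambda_i/(\lambda_{3-i}\ep)$, there are
$\ll Y\ep^{-2}(X_\ep/|D|)^{1/3}$ pairs of vectors.

Let $n_H$ be the part of $n$ supported on the primes of $H$. Proposition
\ref{prop:fibre} (2) and (3) give
\[
\prod_\nu I_\nu\ll(X_\ep/|D|)^{1/2+\eta}n_H(nM)^\eta .
\]
Summing over $D_0$, we obtain
$\ll\sigma Y\ep^{-2}X_\ep M^\eta\sum_nn^{-2+\eta}n_3^2\max_{H\le M}n_H$.
With this last $\eta$, we have $n_H\le n(M/\operatorname{rad}n)^{4\eta}$.
The Euler product for
$\sum n^{-1+\eta}n_3^2(\operatorname{rad}n)^{-4\eta}$ converges, which
proves (1).

(2) Here $z_i=s_i^2$ and $y_i=2s_i^3$, with integers $s_i\ll R_i$ not both
zero. Put $b_i=|x_i|/B_i$. Apart from the factors $\cL$, Proposition
\ref{prop:fibre} (1) and (3) bound $\prod I_\nu$ by
\[
H^\eta\prod_i\frac{\gcd(H_i,s_i^2)}{\max(b_i,s_i^2/R_i^2)} .
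\]
The sum of the $i$-th factor over $s_i\ne0$ is
$\ll R_iH_i^{1/2+\eta}b_i^{-2/3}$. If $s_1s_2\ne0$, the factors $\cL$ at
$30H\infty$ cost a further $(H/b_1b_2)^\eta$ in this sum. The other factors
$\cL$ occur only at common divisors of $s_1$ and $s_2$, and cost a
convergent sum $\sum j^{\eta-2}$. As $R_1R_2=\ep^2Z$, these points give
\[
\ll\ep^2Z^2\sum_{H\le M}H^{-1/2+\eta}\ll\ep^2Z^2M^\eta .
\]
The points with $s_2=0$ give $\ll Z^{1+\eta}R_1\sum_{H_1,H_2}H_1^{-1/2}$.
The product $j$ of the primes $p\ge7$ with $\ord_pH_2=1$ divides $H_1$. So
the last sum is
\[
\ll Z^\eta\sum_{j\ll B_2}j^{-1/2}(B_2/j)^{1/2}\ll Z^\eta B_2^{1/2}.
\]
These points thus give $O(\ep Z^{11/6+\eta})$. They exist only if
$R_1\gg1$, which implies $\ep\gg Z^{-2/3}$, and then the bound is
$O(Z^2\ep^{6/5})$. The case $s_1=0$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cusp}]
Part (1) is Lemma \ref{lem:mass} (3) with $M=1$. Call an element of
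$\Omega$ \emph{ordinary} if $v_1$ has $\kappa\bar\kappa\ne0$. This is
automatic unless $x_1/x_2$ is a cube. Lemmas \ref{lem:mass} (3) and
\ref{lem:short}, with $M=\ep^{-20}$, prove the bound in (2) for all
ordinary elements.

For (3), consider the set where $a_1\asymp\ep_1$ and $a_2\asymp\ep_2$. By
the above, its ordinary part has measure $\ll\cM$ and also
$\ll\cM\sigma Y\ep_1^{6/5}$. The same holds for the union of these sets
over $\ep_2$, whose measure is therefore
$\ll\cM(\sigma Y)^{19/20}\ep_1^{1.14}$. This handles the first term of
$\cE$.

If $D$ is not identically zero on $\Pi$, then $\gg\ep_2/\ep_1$ vectors
$nv_1+v_2$ have $D\ne0$ and norm $O(\ep_2)$. By Lemma \ref{lem:short} (1),
the part of our set where this happens and $H\le M$ has measure
\begin{equation}\label{eq:plane}
\ll Z^2\sigma YM^\eta\ep_1\ep_2^3 .
\end{equation}
Taking $M=\ep_1^{-20}$ removes the condition on $H$ and gives
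$\cM\sigma Y\ep_1^{1-\eta}\ep_2^3$. Take the geometric mean of this,
$\cM\sigma Y\ep_1^{6/5}$ and $\cM$, with weights $2/5$, $11/20$ and $1/20$.
The result is $\ll\cM(\sigma Y)^{19/20}\ep_1^{1.05}\ep_2^{1.2}$, which
handles the second term of $\cE$.

It remains to treat the elements which are not ordinary. There $v_1$ lies
in the second or third factor of $K^3$, say the second. Let
$U\subset\A_K$ be the intersection of that factor with the adelic unit box
belonging to $t=1$. Let $U_\ep$ be obtained by shrinking its real part by
$\ep$. The intersection of $\Lambda_g$ with this factor has covolume
$\asymp|t|/\vol U$, and this is $\gg a_1a_2$. After unfolding over
$K^\times$, the $t$ in our set have volume
\[
\ll\frac{(YZ)^\eta}{\ep_1\ep_2\vol U}
\int_{\A_K^\times\cap U_{O(\ep_1)}}|t|^{1+\eta}\,d^\times t
\ll(YZ)^\eta\,\frac{\ep_1}{\ep_2}.
\]
Here we used the truncation of $|t|$ to insert the factor $|t|^\eta$, and
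computed the integral as an Euler product. So the measure of the set is
$\ll Z^{3/2}(YZ)^\eta\ep_1/\ep_2$. This suffices for the first term of
$\cE$, in which $\ep_2\gg1/Y$. For the second, its geometric mean with
\eqref{eq:plane}, taken with $M\asymp Z$, is
$(\sigma Y)^{1/2}Z^{7/4}(YZ)^\eta\ep_1\ep_2$. There are only $O((YZ)^\eta)$
dyadic ranges, since $a_1\gg(YZ)^{-O(1)}$ by the product formula. This
proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Consider the pairs with $\lambda(\beta_i)\asymp\lambda_i\le1$. Shortest
vectors give fundamental points. By \eqref{eq:red}, after undoing the
dilation their forms lie in compact sets with $D\ne0$ at each
$\nu\mid30\infty$. By Proposition \ref{prop:lift} they have bounded lifts
at those places. By \eqref{eq:xi}, these lifts stay bounded under a subset
of $T(\Q_\nu)$ of volume $\gg1$. Also $I_p\ge1$ for $p\ge7$. So, after
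multiplying its lifts by a fixed power of $30$, each point contributes
$\gg1$ to the integral over $\Omega$ of the number in Lemma
\ref{lem:count} (1). By Proposition \ref{prop:cusp}, the number of pairs is
\[
\ll\int_\Omega(Y^4+\cE)\,d\mu
\ll\sigma^{19/20}(X\lambda_1^2\lambda_2^2+X^{9/10}).
\]
There are $O(\log^22X)$ dyadic ranges, because $B_i\gg1$. By Scholz's
theorem, $h_3(D_{E_2})^2$ is at most a constant times one plus the number
of pairs belonging to $E_2$. Therefore
$\sigma(X)\ll\sigma(C_0X)^{19/20}$. Iterate this inequality, and use the
trivial bound $\sigma(X)\ll X^2$. It follows that $\sigma$ is bounded.
Summing over dyadic ranges now gives the second assertion.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix a small $\delta>0$. We shall choose in turn a set $S$ as in Lemma
\ref{lem:mass} with $p_0$ large, a weight $\varphi$, a small $\lambda_0$, a
large $\lambda_2$ and a small $\lambda_1$. Then we let $X\to\infty$. Each
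choice may depend on the earlier ones.

At each $\nu\in S$ choose $\Delta_1$ as follows. It is $-1/2$ at $\infty$.
At $p$ it is a unit for which $\Q_p(\sqrt{\Delta_1})$ is an unramified
field. Apply the construction of Section \ref{sec:lift} locally, to the two
trivial classes and two primitive vectors. We can choose the vectors so
that $x_iy_iz_ik\bar k\ne0$ and $x_1/x_2$ is not a cube in $\Q_2$. This
gives a point over $\Q_S=\prod_{\nu\in S}\Q_\nu$. It has a lift by
Proposition \ref{prop:lift} (1).

We work in a small neighbourhood of this point. There $x_1,z_1,D,x_2,z_2$
are coordinates, and both $\beta_i$ are cubes. Let
\[
\varphi=\varphi_1(x_1,z_1,D)\,\varphi_2(x_2,z_2)\,|y_2|_S ,
\]
where $\varphi_1,\varphi_2\ge0$ are continuous, locally constant at the
finite places and of small support. We normalize them by
\[
\int\varphi_1\,\frac{dx_1\,dz_1\,dD}{|y_1|_S}=\int\varphi_2\,dx_2\,dz_2=1 .
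\]
We evaluate these weights at rational points after undoing the dilation.
Factors $\pm2^a3^b$ in differential forms may be ignored, since they have
$S$-adic absolute value $1$.

Let $\mathcal F$ be the set of $\beta_1$ in the support of $\varphi_1$
which come from an integral form with $\Delta_1$ squarefree and
$\gcd(x_1,z_1)$ divisible by no prime outside $S$. Then $d=-\Delta_1$
satisfies $d\le X$ and $d\equiv19\pmod{24}$. No split prime divides
$\beta_1$, and its norm is a cube, so $\beta_1\in\Sel_0(E_1)$. It arises
from a primitive vector of norm $\asymp\lambda_1$. For small $\lambda_1$ a
class has at most two such vectors, and for large $X$ the trivial class has
none.

\begin{lem}\label{lem:family}
For large $X$ we have
$\sum_{\beta_1\in\mathcal F}\varphi_1\ge(1-\delta)X\lambda_1^2$.
\end{lem}

\begin{proof}
Count the forms with $0\le r<|x|$ which, at the primes of $S$, are integral
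translates of forms close to the chosen one. Under our gcd condition they
give distinct $\beta_1$. Since
\[
dx\,dr\,dc\,de=\pm\frac{dr}x\cdot\frac{dx\,dz\,d\Delta}{2y},
\]
their weighted number before sieving is asymptotic to $X\lambda_1^2$. The
conditions at $p\notin S$ remove a set of density $O(p^{-2})$, on which
$p^2\mid\Delta$ or $p\mid x,r$. For the primes $p>U$, the latter case
removes $O(X/U)$ forms. The former removes $O(XU^{-1/2})$ forms, by the
bound for the number of classes in the proof of Lemma \ref{lem:short} and
$\sum_{|D_0|\le X}h_3(D_0)\ll X$. Let $X\to\infty$ and then $U\to\infty$.
The proportion that survives is $1-O(1/p_0)$.
\end{proof}

For $\beta_1\in\mathcal F$, let $n(\beta_1)$ be the number of nontrivial
$\beta_2\in\Sel_0(E_2)$ with $\langle\beta_1,\beta_2\rangle=1$.

\begin{prop}\label{prop:mean}
For large $X$ we have
\[
\sum_{\beta_1\in\mathcal F}\varphi_1\,n(\beta_1)
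\le(1+O(\delta))X\lambda_1^2,
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
\emph{Step 1: from classes to points.} By Theorem \ref{thm:pairs}, the
classes with $\lambda(\beta_2)\le\lambda_0$ contribute at most
$\delta X\lambda_1^2$ if $\lambda_0$ is small. This choice is independent
of $\lambda_1$.

Let $\beta_0$, with $(\beta_0)=\fa^3$, represent one of the other classes.
It is a cube at every place of $S$. This is clear at $3$ and $\infty$. If
$p\equiv2\pmod3$, then $p$ splits in $E_2$, and all units are cubes. If
$p\equiv1\pmod3$, then $p$ is inert, and a unit whose norm is a cube is a
cube. Consequently $u\mapsto\beta_0u^3$ maps an open subset of
$E_2\otimes\Q_S$ bijectively onto our neighbourhood in the variables
$x_2,z_2$. Here $z_2$ is the rational cube root of the norm of $\beta_0$
times the norm of $u$. In a basis of $\fa^{-1}$ the Jacobian is $y_2$, up
to sign and a power of $3$.

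Each $u\in\fa^{-1}\otimes\Z[1/S]$ in this subset which is primitive outside
$S$ gives a fundamental point. Since $\lambda(\beta_0)>\lambda_0$, the
lattices lie in a compact family. So for large $\lambda_2$ the sum of
$\varphi$ over these points is at least $(1-\delta)\lambda_2^2\varphi_1$,
uniformly. Let $\Sigma$ be the sum of $\varphi$ over all fundamental points
with $\beta_1\in\mathcal F$ and $\langle\beta_1,\beta_2\rangle=1$. It now
suffices to prove
\begin{equation}\label{eq:goal}
\Sigma\le(1+O(\delta))X\lambda_1^2\lambda_2^2=(1+O(\delta))Z^2Y^4 .
\end{equation}

\emph{Step 2: from points to vectors.} From now on $dt=|\omega|$ at all
places of $S$. Near the chosen lift, the map from $(x,v)$ to points is a
submersion whose fibres are open subsets of orbits of $T$. So there is a
continuous $\Phi_S(x,v)\ge0$, locally constant at the finite places and
supported near that lift, with
\[
\int_{T(\Q_S)}\Phi_S(x,tv)\,dt=\varphi .
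\]
If the supports are small enough, $\prod_{p\in S}\{\rho,\kappa\}_p$ has a
constant value $\zeta$ on the support of $\Phi_S$.

To compare measures, take products over the three conjugates of $\kappa$.
Up to roots of unity and powers of $2$ and $\iota$,
\begin{gather*}
\prod d\kappa\,d\bar\kappa=x_1^2P^2\,dv,\qquad
\prod d(\kappa\bar\kappa)=\theta^3P\,dz_1\,dz_2\,dQ,\\
\prod\frac{d\kappa}\kappa=P\,\omega\,\frac{dk}k,\qquad
\frac{dk}k=\frac{x_1^2\,dD}{\theta^3y_1y_2},
\end{gather*}
the last for fixed $z_1,z_2$ on $C$. Hence
$dv/dQ=\omega\,dz_1\,dz_2\,dD/y_1y_2$, and so
\begin{equation}\label{eq:one}
\int_{\Q_S^2}\int_{C(\Q_S)}\Phi_S\,\Bigl|\frac{dv}{dQ}\Bigr|\,dx=1 .
\end{equation}
Let $\Phi^x$ be the product of $\prod_{p\notin S}1_{\Z_p^6}$ and the
dilated function $\Phi_S(x,\cdot)$.

\emph{Step 3: the pairing.} By reciprocity,
$\psi(t)=\prod_p\{\theta,t_p\}_p$ is a cubic character of $T(\A)/T(\Q)$. It
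is nontrivial. Indeed, $K(\theta)\ne K(\zeta_9)$, as only the latter is
abelian over $\Q$. So some prime $p=\pi\bar\pi\not\equiv1\pmod9$ outside
$S$ and prime to $P$ splits completely in $K(\theta)$. An element of
$T(\Q_p)$ with valuations $(1,-1,0)$ above $\pi$ has
$\psi=(\zeta_3/\pi)^{\pm2}\ne1$.

Let $\kappa$ be a rational lift of a point counted in $\Sigma$. Consider
the $t\in T(\A)$ such that $\Phi^x(t\kappa)\ne0$ and such that, for each
$p\notin S$, the vector $t_p\kappa$ lies in the $T_p$-orbit given by
Proposition \ref{prop:rec}. The integral of $\Phi^x(t\kappa)$ over these
$t$ is $\varphi/Z$. The primes of $S$ contribute nothing to the pairing,
because both $\beta_i$ are cubes there. So for these $t$, reciprocity in
$K(\theta)$ gives
\[
1=\langle\beta_1,\beta_2\rangle=\prod_{p\notin S}\{\rho,t_p\kappa\}_p
=\zeta^{-1}\prod_p\{\rho,t_p\kappa\}_p=\zeta^{-1}\psi(t).
\]
By positivity,
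\begin{equation}\label{eq:fold}
\Sigma\le Z\sum_x\int_{\substack{t\in T(\A)/T(\Q)\\ \psi(t)=\zeta}}
\ \sum_{v\in C(\Q)}\Phi^x(tv)\,dt .
\end{equation}
The domain of integration is one third of the torus quotient. By Lemma
\ref{lem:mass} (1), its volume is at most $L_S(x)$.

\emph{Step 4: the count.} Where $a_1\ge Y^{-1/2}$, apply Lemma
\ref{lem:count} (2). The volume of $C(\Z_p)$ is $1+O(p^{-2})$, so the
primes outside $S$ give a factor $1+O(1/p_0)$. Then sum over $x$, using
Lemma \ref{lem:mass} (2) and \eqref{eq:one}. For large $Y$ and $X$, this
part of \eqref{eq:fold} is at most $(1+O(\delta))Z^2Y^4$.

On the remaining part use Lemma \ref{lem:count} (1) and Proposition
\ref{prop:cusp}, where now $\sigma\ll1$. As $X\to\infty$ with $Y$ fixed,
this part is
\[
\ll Y^4\mu(a_1<Y^{-1/2})+\int\cE\,d\mu\ll Z^2Y^{3.96},
\]
only non-cubes $x_1/x_2$ being involved. The implied constant depends on
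$S$, $\Phi_S$ and $\lambda_2$, but not on $\lambda_1$. Taking $\lambda_1$
small makes $Y$ large, and \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The number $n(\beta_1)+1$ is a power of $3$, so $n(\beta_1)$ is either $0$
or at least $2$. By Lemma \ref{lem:family} and Proposition
\ref{prop:mean},
\[
\sum_{\substack{\beta_1\in\mathcal F\\ n(\beta_1)=0}}\varphi_1
\ge\Bigl(\frac12-O(\delta)\Bigr)X\lambda_1^2 .
\]
Fix $\delta$ so small that the bracket is positive. Then $\gg X$ elements
of $\mathcal F$ satisfy the hypothesis of Proposition \ref{prop:crit}, and
their $d$ have the required property. For each such $d$ the group
$\Sel(E_1)$ has order $3$, so $d$ arises from at most four elements of
$\mathcal F$. Hence there are $\gg X$ values of $d$.
\end{proof}

\end{document}
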